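\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[pdfborder={0 0 0}]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
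\newcommand{\op}[1]{{}^{o}\!#1}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cost}{cost}
\numberwithin{equation}{section}

\begin{document}

\title{Complete Duality for\\ Optimal Skorokhod Embeddings of Markov Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider transport along the paths of a Markov process: the process is to be stopped in a prescribed distribution so as to maximize an expected reward. Using additive functionals as Lagrange multipliers, we prove that there is no duality gap and that dual optimizers exist. The result holds for all c\`adl\`ag strong Markov processes on Polish spaces, all nonnegative optional rewards, and all marginals that can be joined by a stopping time with $\sigma$-finite occupation measure. It yields a description of the polar sets and a monotonicity principle. For Brownian martingales in dimension $d\geq2$, we deduce that both the maximization and the minimization of the expected distance have a unique solution, of barrier type, whenever the first marginal is absolutely continuous.
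\end{abstract}

\section{Introduction}\label{se:intro}

Let $X$ be a strong Markov process with initial law $\mu$ and let $\nu$ be a second probability on its state space. An \emph{embedding} of $\nu$ is a finite, possibly randomized stopping time $\tau$ such that $X_\tau\sim\nu$. We may think of $\tau$ as a transport from $\mu$ to $\nu$ in which mass has to travel along the paths of $X$. The time spent on the way is recorded by the \emph{occupation measure}
$$
  \xi_\tau(g)=E\bigg[\int_0^\tau g(X_t)\,dt\bigg].
$$
A recurrent process can waste any amount of time before it is stopped, so one restricts attention to the set $\cT(\mu,\nu)$ of \emph{minimal} embeddings, those with the least occupation measure. They exist as soon as some embedding has a $\sigma$-finite occupation measure, and this will be our only condition on the marginals. For a transient process all embeddings are minimal, whereas for Brownian motion we recover the usual requirement of uniform integrability (Remark~\ref{rk:minimal}). Given a reward process $G$, the \emph{optimal Skorokhod embedding} problem is
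\begin{equation}\label{eq:primal}
  \bS(G)=\sup_{\tau\in\cT(\mu,\nu)}E[G_\tau].
\end{equation}

Several transport problems are of this form. If $X$ is a Brownian motion on~$\R$ and $G_t=f(X_0,X_t)$, then~\eqref{eq:primal} is martingale optimal transport on the line; path-dependent rewards lead to the theory of Beiglb\"ock, Cox and Huesmann~\cite{BCH}. Brownian motion in $\R^d$ gives the transport associated with the subharmonic order~\cite{GKL,GKPmonge}. For a uniform motion, \eqref{eq:primal} is the Monge--Kantorovich problem, and for $X_t=t$ in a nontrivial filtration it is optimal stopping under a distribution constraint~\cite{BM,BEES}. The aim of this paper is a duality theory for~\eqref{eq:primal}, including existence in the dual problem, which asks for no regularity of the transition function, the marginals or the reward.

\subsection{Earlier Duality Results}

The standard dual problem is to minimize $E[M_0]+\nu(\psi)$ over martingales~$M$ and functions $\psi$ such that
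\begin{equation}\label{eq:classical}
  M_t+\psi(X_t)\geq G_t,\quad t\geq0.
\end{equation}
For semicontinuous rewards, the absence of a duality gap is known in several settings~\cite{BCH,GKPsub,GTT}. The infimum is in general not attained.

Following Beiglb\"ock, Nutz and Touzi~\cite{BNT}, we call a duality \emph{complete} if it provides equality of the values and a dual optimizer for all nonnegative measurable rewards, as Kellerer's theorem~\cite{Kellerer} does for classical transport. They obtained such a result for martingale transport on the line by two relaxations: the dual inequality is imposed only between the barriers that no martingale can cross, and $\psi$ has to be integrable only after the addition of a concave function, the \emph{moderator}. This was extended to several periods in~\cite{NST}. Beiglb\"ock, Nutz and Stebegg~\cite{BNS} established a complete duality for~\eqref{eq:primal} when $X$ is a one-dimensional Brownian motion started at the origin, with $M$ a local martingale. These results rest on compactness properties of functions on an interval.

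Beyond the line, dual existence for~\eqref{eq:primal} has been obtained by Ghoussoub, Kim and Palmer under structural conditions that give a Sobolev bound on~$\psi$. They treat Brownian motion in $\R^d$ with Lagrangian costs in~\cite{GKPpde} and with costs $c(X_0,X_t)$ having a bounded Laplacian in the second variable in~\cite{GKPmonge}. In~\cite{GKPsub}, they cover discrete state spaces and a class of symmetric Feller processes with a Poincar\'e inequality, the cost being a submartingale with suitably bounded increments. As is pointed out there, some structure is indispensable for attainment in~\eqref{eq:classical}; it already fails for the reward $|X_t-X_0|$. We are not aware of a complete duality for planar Brownian motion, or for a general class of Markov processes.

\subsection{Duality for Markov Processes}

Our starting point is that the concave moderator $\chi$ of~\cite{BNT} matters only through the compensator of $\chi(X)$, a mixture of local times. We therefore replace~\eqref{eq:classical} by
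\begin{equation}\label{eq:introDual}
  M_t+A_t+\psi(X_t)\geq G_t\quad\mbox{on}\quad\{A_t<\infty\},
\end{equation}
where $A$ is an increasing \emph{additive functional} of $X$ and $M$ is a local martingale, normalized so that $M+A\geq0$ and $\psi\geq0$. It turns out that $E[A_\tau]$ has the same value $\xi[A]$ for all $\tau\in\cT(\mu,\nu)$, so that $A$ is a legitimate Lagrange multiplier. On the line, $\xi[A]$ corresponds to the generalized integral $(\mu-\nu)(\chi)$ of~\cite{BNT} by the It\^o--Tanaka formula. We allow $A$ to jump from the left and from the right and to take the value $\infty$. Its explosion accounts for the barriers, so that one object takes care of both relaxations.

Our main result (Theorem~\ref{th:duality}) is that
\begin{equation}\label{eq:introMain}
  \sup_{\tau\in\cT(\mu,\nu)}E[G_\tau]=\min_{(M,\psi,A)}\big\{E[M_0]+\nu(\psi)+\xi[A]\big\}
\end{equation}
for every c\`adl\`ag strong Markov process on a Polish space and every optional $G\geq0$, the minimum being attained whenever it is finite. No Feller property, symmetry, transience or quasi-left-continuity is assumed. The new variable is essential: without it, the duality gap can be infinite even for $G_t=t$, regardless of how $\nu(\psi)$ is interpreted (Example~\ref{ex:needA}).

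The proof does not start from a description of the barriers, and it uses no compactness of superharmonic functions. We first show that a stopping rule can be completed to a minimal embedding provided it exceeds neither the target $\nu$ nor the least occupation measure (Lemma~\ref{le:completion}). The constraints of~\eqref{eq:primal} thus become two inequalities, whose multipliers $\psi$ and $\int g(X_s)\,ds$ are nonnegative. Increasing processes are compact up to convex combinations, additivity survives in the limit, and $M$ can be constructed afterwards. The passage from semicontinuous to measurable rewards then follows the capacity argument of~\cite{BNT,Kellerer}. The structure of the polar sets (Theorem~\ref{th:polar}) and a monotonicity principle (Corollary~\ref{co:monotonicity}) come out as consequences.

For Brownian motion in $\R^d$ and marginals with bounded densities, $A$ is the compensator of a superharmonic function, and~\eqref{eq:introDual} takes the form~\eqref{eq:classical} (Proposition~\ref{pr:superharmonic}). We also apply the duality to Monge's distance cost in dimension $d\geq2$. Uniqueness and the barrier form of the minimizer of $E|X_\tau-X_0|$ were proved in~\cite{GKPmonge} for compactly supported marginals with continuous densities or, under a further condition on $\mu$, with disjoint supports; radially symmetric marginals are treated in~\cite{GKL}. Theorem~\ref{th:monge} covers both the minimum and the maximum, for any absolutely continuous $\mu$ and without any regularity of $\nu$. It is a counterpart in $\R^d$ of the results of Hobson and Klimmek~\cite{HK} and Hobson and Neuberger~\cite{HN}. We should stress that for $d\geq2$, transport by arbitrary martingales is a different problem, which we do not address; see~\cite{DeMarch}.

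Section~\ref{se:prelim} introduces minimal embeddings, and Section~\ref{se:integral} defines the integral $\xi[A]$. The closedness of the dual domain is proved in Section~\ref{se:closedness}, and Section~\ref{se:usc} deals with semicontinuous rewards. The main results follow in Section~\ref{se:main}. Section~\ref{se:brownian} is devoted to Brownian motion and Section~\ref{se:counter} to counterexamples.

\section{Preliminaries on Minimal Embeddings}\label{se:prelim}

Let $\cX$ be a Polish space and let $W$ be the space of c\`adl\`ag paths $\R_+\to\cX$, with shifts $\theta_t$. We fix a Borel family $(P_x)_{x\in\cX}$ of laws on $W$ under which the coordinate process starts at $x$ and is strong Markov for its right-continuous natural filtration. Killing can be included by adding a cemetery to $\cX$.

A \emph{realization} consists of a Polish space $\Omega$ with a finite Borel measure $P$ and completed $\sigma$-field $\cF$, a filtration $(\cF_t)$ satisfying the usual conditions, and a c\`adl\`ag adapted process $X$ such that $\theta_\sigma X$ has conditional law $P_{X_\sigma}$ given $\cF_\sigma$, for all finite stopping times~$\sigma$. We set $\cF_\infty:=\cF$. The filtration may be larger than the one generated by $X$. We fix a realization where $P$ is a probability and $X_0\sim\mu$; others, such as the canonical one on $W$ with a finite initial measure, occur only as tools. Functions on $W$ are identified with their composition with $X$. Relations between processes or random sets hold up to evanescence; our reference for the general theory of processes is~\cite{DM}.

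A \emph{randomized stopping time} is a $[0,\infty]$-valued stopping time on $\Omega\times[0,1]$, equipped with $P\otimes\mathrm{Leb}$ and the usual augmentation of $\cF_t\otimes\mathcal B([0,1])$. We keep the notation $P$ and $\cF_t$ on that space and add further independent uniform variables when needed; the strong Markov property persists by Fubini's theorem. For a randomized stopping time $\rho$ on the canonical realization, we always take a version for the uncompleted right-continuous filtration, so that $\sigma+\rho\circ\theta_\sigma$ is a randomized stopping time whenever $\sigma$ is. Two randomized stopping times can be \emph{superposed} by taking the disjoint union of their realizations; then the initial, terminal and occupation measures add up.

Let $U^\lambda g(x)=E_x[\int_0^\infty e^{-\lambda t}g(X_t)\,dt]$ be the resolvent. As $\lambda U^\lambda g\to g$ for bounded continuous $g$ when $\lambda\to\infty$, finite measures $\beta,\beta'$ satisfy
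\begin{equation}\label{eq:resolventOrder}
  \beta U^\lambda\leq\beta'U^\lambda\ \mbox{ for all }\lambda>0\quad\Longrightarrow\quad\beta\leq\beta'.
\end{equation}
For $\lambda>0$ and a bounded Borel function $\Phi:W\to\R_+$, set
\begin{equation}\label{eq:defC}
  C^\Phi_t:=\Phi-\Phi\circ\theta_t+\lambda\int_0^t\Phi\circ\theta_s\,ds.
\end{equation}
If $\tau$ embeds $\nu$, the strong Markov property gives
\begin{equation}\label{eq:expC}
  E[C^\Phi_\tau]=\mu(a)-\nu(a)+\lambda\xi_\tau(a),\qquad a(x):=E_x[\Phi].
\end{equation}
For $\Phi=\int_0^\infty e^{-\lambda s}g(X_s)\,ds$ we have $C^\Phi_t=\int_0^tg(X_s)\,ds$, and hence
\begin{equation}\label{eq:balance}
  (\mu+\lambda\xi_\tau)U^\lambda=\xi_\tau+\nu U^\lambda,\quad\lambda>0.
\end{equation}
We shall need a converse to~\eqref{eq:balance}. It is a version of Rost's theorem~\cite{Rost}, and we include a proof in the present generality. Call a measure \emph{tame} if it is bounded above by a $\sigma$-finite measure which is the occupation measure of a finite randomized stopping time on some realization. By superposition, sums of two tame measures are tame.

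\begin{lemma}\label{le:finite}
A randomized stopping time $\rho$ with tame occupation measure is a.s.\ finite.
\end{lemma}

\begin{proof}
Let $\xi_\rho\leq\xi_\tau$, where $\tau$ is finite and $\xi_\tau(c)<\infty$ for a Borel function $c:\cX\to(0,1]$. Set $K_t=\int_0^tc(X_s)\,ds$ and $w_n(x)=E_x[e^{-nK_\infty}]$. By the Markov property,
$$
  \xi_\rho(ncw_n)=E\big[(e^{-n(K_\infty-K_\rho)}-e^{-nK_\infty})\1_{K_\infty<\infty}\big].
$$
As $K$ is strictly increasing, this tends to $P\{\rho=\infty,K_\infty<\infty\}$, which equals $P\{\rho=\infty\}$ because $E[K_\rho]<\infty$. The same computation for $\tau$ shows that $\xi_\rho(ncw_n)\leq\xi_\tau(ncw_n)\to0$.
\end{proof}

A \emph{marked stopping time} is a pair $(\sigma,\Theta)$ of a randomized stopping time and an event $\Theta\in\cF_\sigma$. We identify it with the law of $(\omega,\sigma,\1_\Theta)$ on $\Omega\times[0,\infty]\times\{0,1\}$, denote the set of these laws by $\cR$, and write
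$$
  \beta_{\sigma,\Theta}:=P(\Theta\cap\{\sigma<\infty,\ X_\sigma\in\cdot\,\}).
$$
The next lemma is a variant of the compactness theorem of~\cite{BC}.

\begin{lemma}\label{le:compact}
The set $\cR$ is convex and weakly compact. For Borel $g\geq0$ and $\lambda>0$, the functionals $\xi_\sigma(g)$ and $\beta_{\sigma,\Theta}(U^\lambda g)$ are lower semicontinuous on~$\cR$.
\end{lemma}

\begin{proof}
A measure $\pi$ with first marginal $P$ belongs to $\cR$ if and only if the processes $K^i_t=\pi([0,t]\times\{i\}\,|\,\omega)$, $i=0,1$, are adapted. Indeed, given such processes, we define $\sigma$ by inverting $K^0+K^1$ at a uniform variable, and we mark with probability $q_\sigma$, where $q$ is an optional density of $dK^1$ with respect to $dK^0+dK^1$. Adaptedness means that $\pi((F-E[F|\cF_t])h)=0$ for all $t$, all bounded random variables $F$ and all continuous $h$ on $[0,\infty]\times\{0,1\}$ which vanish after time $t$.

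Since the first marginal is fixed, $\cR$ is tight, and weak convergence implies the convergence of the integrals of all bounded measurable functions that are continuous in $(t,i)$; see~\cite{JM}. Thus, $\cR$ is convex and compact. The two functionals are the integrals of $\int_0^tg(X_s)\,ds$ and $i\1_{t<\infty}\int_0^\infty e^{-\lambda s}g(X_{t+s})\,ds$, which are increasing limits of such functions.
\end{proof}

\begin{proposition}\label{pr:rost}
Let $\gamma,\gamma'$ be finite measures of equal mass and let $\eta$ be a tame measure such that $(\gamma+\lambda\eta)U^\lambda\leq\eta+\gamma'U^\lambda$ for all $\lambda>0$. On the canonical realization with initial measure $\gamma$, there is an embedding $\rho$ of $\gamma'$ with $\xi_\rho\leq\eta$.
\end{proposition}

\begin{proof}
Fix $\lambda$ and set $Q=\lambda U^\lambda$, $m=\lambda\eta+\gamma'Q$ and $p=d(\gamma'Q)/dm$. Let $e_1<e_2<\dots$ be the points of an independent Poisson process of rate $\lambda$ and let $\rho_\lambda$ be the rule that stops at $e_k$ with probability $p(X_{e_k})$, if it has not stopped before. The laws $\alpha_k$ of $X_{e_k}$ on $\{\rho_\lambda\geq e_k\}$ satisfy
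$$
  \alpha_1=\gamma Q,\qquad\alpha_{k+1}=((1-p)\alpha_k)Q.
$$
Since $(1-p)m=\lambda\eta$ and $(\gamma+\lambda\eta)Q\leq m$, induction on the partial sums yields $\sum_k\alpha_k\leq m$. Therefore,
$$
  \xi_{\rho_\lambda}=\lambda^{-1}\textstyle\sum_k\alpha_k\leq\eta+\gamma'U^\lambda.
$$
The right-hand side is tame, $\gamma'U^\lambda$ being the occupation measure of an exponential time. Thus $\rho_\lambda$ is finite, and its terminal measure $p\sum_k\alpha_k\leq\gamma'Q$ equals $\gamma'Q$ by comparison of masses.

Let $\rho$ be a cluster point of $\rho_\lambda$ as $\lambda\to\infty$, all paths being marked. Lemma~\ref{le:compact} gives $\xi_\rho\leq\eta$, so that $\rho$ is finite. By the same lemma and the resolvent equation, its terminal measure $\beta$ satisfies $\beta U^r\leq\lim_\lambda\lambda\gamma'U^\lambda U^r=\gamma'U^r$ for all $r>0$. Now~\eqref{eq:resolventOrder} and the equality of the masses show that $\beta=\gamma'$.
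\end{proof}

\emph{For the rest of the paper, we assume that $\nu$ admits an embedding with $\sigma$-finite occupation measure.}

\begin{proposition}\label{pr:least}
Among the occupation measures of the embeddings of~$\nu$ there is a least one, denoted by $\xi$. The set $\cT=\cT(\mu,\nu)$ of embeddings with $\xi_\tau=\xi$ is weakly compact as a set of laws on $\Omega\times\R_+$.
\end{proposition}

\begin{proof}
Let $\tau_0$ be an embedding and let $c>0$ satisfy $\xi_{\tau_0}(c)<\infty$. By Lemma~\ref{le:finite} and~\eqref{eq:resolventOrder}, the embeddings with $\xi_\sigma\leq\xi_{\tau_0}$ are described within~$\cR$ by the closed conditions $P(\Theta)=1$, $\xi_\sigma\leq\xi_{\tau_0}$ and $\beta_{\sigma,\Theta}U^\lambda\leq\nu U^\lambda$, $\lambda>0$. Hence they form a compact set. Let $\xi$ be the occupation measure of a minimizer of $\xi_\sigma(c)$ on this set. If $\tau$ is any embedding, then $\eta=\xi\wedge\xi_\tau$ satisfies $(\mu+\lambda\eta)U^\lambda\leq\eta+\nu U^\lambda$ by~\eqref{eq:balance}. Proposition~\ref{pr:rost} and the choice of $\xi$ imply $\xi(c)\leq\eta(c)$; that is, $\xi\leq\xi_\tau$. Compactness of $\cT$ follows by taking $\tau_0\in\cT$.
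\end{proof}

\begin{remark}\label{rk:minimal}
(i) If $\mu U^0$ is $\sigma$-finite, all embeddings are minimal, as $\xi_\tau=\mu U^0-\nu U^0$.

(ii) Let $X$ be a Brownian motion in $\R^d$ and let $\mu,\nu$ have finite first moments. The function $\phi(x)=(1+|x|^2)^{1/2}$ satisfies $\Delta\phi>0$. By It\^o's formula and the lemmas of Fatou and Scheff\'e, any embedding satisfies $\nu(\phi)\leq\mu(\phi)+\frac12\xi_\tau(\Delta\phi)$, with equality if and only if the stopped process $X^\tau$ is uniformly integrable. Hence, if uniformly integrable embeddings exist, they are precisely the minimal ones.
\end{remark}

The following completion property is the reason why nonnegative multipliers will suffice.

\begin{lemma}\label{le:completion}
Let $(\sigma,\Theta)\in\cR$ satisfy $\xi_\sigma\leq\xi$ and $\beta_{\sigma,\Theta}\leq\nu$. Then there exists $\tau\in\cT$ such that $\tau\geq\sigma$, with equality on $\Theta$.
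\end{lemma}

\begin{proof}
By Lemma~\ref{le:finite}, $\sigma$ is finite. Let $\gamma$ be the law of $X_\sigma$ on $\Theta^c$, let $\gamma'=\nu-\beta_{\sigma,\Theta}$ and $\eta=\xi-\xi_\sigma$. We subtract the identity~\eqref{eq:balance} for $\sigma$ from the one for $\xi$; all measures involved are $\sigma$-finite. This gives $(\gamma+\lambda\eta)U^\lambda=\eta+\gamma'U^\lambda$. With $\rho$ as in Proposition~\ref{pr:rost}, the time $\tau=\sigma+\1_{\Theta^c}\,\rho\circ\theta_\sigma$ embeds $\nu$ and satisfies $\xi_\tau\leq\xi$.
\end{proof}

\section{The Integral of an Additive Functional}\label{se:integral}

\begin{definition}
An \emph{additive functional} is a Borel function $A:\R_+\times W\to[0,\infty]$ such that $A_0=0$ and $A_{t+s}=A_t+A_s\circ\theta_t$ for all $s,t\geq0$, identically on $W$.
\end{definition}

The paths of $A$ are nondecreasing, but no continuity is required from either side. In this section, adaptedness is not needed either.

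\begin{proposition}\label{pr:invariance}
Let $\tau,\tau'$ be finite randomized stopping times, possibly on different realizations, having the same initial and the same terminal measure. If $\xi_{\tau'}\leq\xi_\tau$, then $E[A_{\tau'}]\leq E[A_\tau]$ for every additive functional $A$.
\end{proposition}

\begin{proof}
We may assume that $A_\tau<\infty$ a.s. By~\eqref{eq:expC},
\begin{equation}\label{eq:compareC}
  E[C^\Phi_{\tau'}]\leq E[C^\Phi_\tau]
\end{equation}
for all $\Phi$ and $\lambda$, and we shall use this three times. Let $\zeta=\inf\{t:A_t=\infty\}$. Additivity implies that $\zeta\circ\theta_t=\zeta-t$ if $A_t<\infty$, and that $\zeta\circ\theta_s\leq t-s+\zeta\circ\theta_t$ for all $s\leq t$.

(i) Let $\lambda=1$ and $\Phi=e^{-\zeta}$. If $A_t<\infty$, then $\Phi\circ\theta_s=e^s\Phi$ for $s\leq t$ and thus $C^\Phi_t=0$. Similarly,
\begin{equation}\label{eq:afterZeta}
  C^\Phi_t=1-\Phi\circ\theta_t+\int_\zeta^t\Phi\circ\theta_s\,ds\geq0,\quad t\geq\zeta.
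\end{equation}
This is strictly positive for $t>\zeta$, because $\Phi\circ\theta_s\geq e^{s-t}\,\Phi\circ\theta_t$. As $C^\Phi_\tau=0$, we conclude from~\eqref{eq:compareC} that $\tau'\leq\zeta$ a.s.

(ii) Let $\lambda=1$ and $\Phi=e^{-\zeta}\1_{\zeta<\infty,\,A_\zeta=\infty}$. Again, $C^\Phi_t=0$ if $A_t<\infty$. Since $A_0=0$, we have $\Phi<1$ on $W$, so that $C^\Phi_\zeta=1-\Phi\circ\theta_\zeta>0$ if $A_\zeta=\infty$. Together with (i) and~\eqref{eq:compareC}, this shows that $A_{\tau'}<\infty$ a.s.

(iii) Let $\lambda,\eps>0$ and set
$$
  R_t=\lambda\int_0^\infty e^{-\lambda s}\exp(-\eps A_{(t+s)\wedge\zeta})\,ds,\qquad\Phi=1-R_0.
$$
The process $R$ is nonincreasing and Lipschitz. On $\{A<\infty\}$, we have $R_t\leq e^{-\eps A_t}$ and $1-\Phi\circ\theta_t=e^{\eps A_t}R_t$, as well as $dR_t=\lambda(R_t-e^{-\eps A_t})\,dt$. Hence, on that set,
$$
  C^\Phi_t=e^{\eps A_t}R_t-R_0-\int_0^te^{\eps A_s}\,dR_s=\int_0^tR_s\,d(e^{\eps A_s}),
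$$
where the last expression is a Riemann--Stieltjes integral. For $r<s\leq t$,
$$
  R_s(e^{\eps A_s}-e^{\eps A_r})\leq1-e^{-\eps(A_s-A_r)}\leq\eps(A_s-A_r),
$$
so that $\eps R_tA_t\leq R_t(e^{\eps A_t}-1)\leq C^\Phi_t\leq\eps A_t$. In view of (ii) and~\eqref{eq:compareC}, it follows that $E[R_{\tau'}A_{\tau'}]\leq E[A_\tau]$. If $A_t<\infty$, then $A_{(t+s)\wedge\zeta}$ is finite for small $s>0$. Therefore, $R_{\tau'}\to1$ if we first let $\eps\to0$ and then $\lambda\to\infty$, and Fatou's lemma yields the claim.
\end{proof}

\begin{definition}
The common value of $E[A_\tau]$ for $\tau\in\cT$ is denoted by $\xi[A]\in[0,\infty]$.
\end{definition}

If $A_t=\int_0^tg(X_s)\,ds$, then $\xi[A]=\xi(g)$. The next comparison will be used in Section~\ref{se:brownian}.

\begin{corollary}\label{co:comparison}
Let $\rho$ be a randomized stopping time, with any finite initial measure $\gamma$, such that $\xi_\rho\leq\xi$. Then $E[A_\rho]\leq\xi[A]$.
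\end{corollary}

\begin{proof}
By Lemma~\ref{le:finite}, $\rho$ is finite; let $\gamma'$ be its terminal measure. By~\eqref{eq:balance} and Proposition~\ref{pr:rost}, there is an embedding $\rho'$ from $\mu+\gamma'$ to $\nu+\gamma$ with $\xi_{\rho'}\leq\xi-\xi_\rho$. Apply Proposition~\ref{pr:invariance} to the superposition of $\rho$ and $\rho'$ on the one hand, and to the superposition of some $\tau\in\cT$ with the time $0$ for the initial measure $\gamma+\gamma'$ on the other.
\end{proof}

\section{Closedness of the Dual Domain}\label{se:closedness}

We first recall a localization property of predictable processes.

\begin{lemma}\label{le:localization}
Let $H$ be a predictable, nondecreasing, $[0,\infty]$-valued process with $H_0=0$. For $c\in\R_+$, there are bounded stopping times $T_1\leq T_2\leq\dots$ with $\{H\leq c\}=\bigcup_n\lb0,T_n\rb$. The set $\{H<\infty\}$ has such a representation with $H_{T_n}\leq n$.
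\end{lemma}

\begin{proof}
Let $S$ be the debut of $\{H>c\}$. The predictable set $\{H>c\}\cap\lb0,S\rb$ is the graph of a strictly positive predictable time. If $(S_n)$ announces that time, we can take $T_n=S\wedge S_n\wedge n$. For the second claim, take the maximum of these times over $c=1,\dots,n$.
\end{proof}

A \emph{moderator} is an additive functional $A$ which is predictable on our realization and satisfies $\xi[A]<\infty$. An optional process $M$ is a \emph{local martingale on} $\{A<\infty\}$ if this set is an increasing union of intervals $\lb0,T_n\rb$, with stopping times $T_n$ such that each $M^{T_n}$ is a c\`adl\`ag local martingale.

\begin{definition}\label{de:dual}
Let $G$ be an optional process with values in $[0,\infty]$. The dual domain $\cD(G)$ consists of all triplets $(M,\psi,A)$ where $A$ is a moderator, $\psi:\cX\to[0,\infty]$ is Borel with $\nu(\psi)<\infty$, and $M$ is a local martingale on $\{A<\infty\}$ with $M_0\in L^1(P)$, such that
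$$
  M+A\geq0\quad\mbox{and}\quad M+A+\psi(X)\geq G\quad\mbox{on}\quad\{A<\infty\}.
$$
We set $\cost(M,\psi,A):=E[M_0]+\nu(\psi)+\xi[A]$ and $\bI(G):=\inf_{\cD(G)}\cost$.
\end{definition}

The set $\cD(G)$ is convex and the cost is affine. Let $(M,\psi,A)\in\cD(G)$ and let $\sigma\leq\sigma'$ be finite randomized stopping times with $A_{\sigma'}<\infty$. There are stopping times $S_n\leq T_n$ such that $M^{S_n}$ is a uniformly integrable martingale and $P\{S_n<\sigma'\}\to0$. Fatou's lemma thus yields
\begin{equation}\label{eq:superm}
  E[M_{\sigma'}+A_{\sigma'}|\cF_\sigma]\leq M_\sigma+E[A_{\sigma'}|\cF_\sigma].
\end{equation}
In particular, for $\tau\in\cT$,
\begin{equation}\label{eq:weak}
  E[G_\tau]\leq E[M_\tau+A_\tau+\psi(X_\tau)]\leq\cost(M,\psi,A),
\end{equation}
so that $\bS(G)\leq\bI(G)$. The purpose of this section is to prove the following.

\begin{proposition}\label{pr:closed}
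Let $G^n\geq0$ be optional processes increasing to $G$ and let $(M^n,\psi_n,A^n)\in\cD(G^n)$ have bounded costs. There exists $(M,\psi,A)\in\cD(G)$ such that
$$
  \cost(M,\psi,A)\leq\liminf_{n\to\infty}\cost(M^n,\psi_n,A^n).
$$
\end{proposition}

We shall not take a limit of the local martingales. Instead, $M$ is recovered from $(\psi,A)$ through the optimal stopping problem
$$
  V(G,\psi,A):=\sup_\sigma E\big[(G_\sigma-\psi(X_\sigma))^+-A_\sigma\big].
$$
Here $\sigma$ ranges over the bounded, non-randomized stopping times for which $A_\sigma$ is bounded, and $(\infty-\infty)^+:=0$.

\begin{lemma}\label{le:snell}
Let $A$ be a moderator, let $\psi\geq0$ be Borel and $\nu$-integrable, and suppose that $V(G,\psi,A)<\infty$. There exists $M$ such that $(M,\psi,A)\in\cD(G)$ and $E[M_0]\leq V(G,\psi,A)$. If $G$ is dominated by a uniformly integrable martingale, then in addition $E[M_\tau]=E[M_0]$ for all $\tau\in\cT$.
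\end{lemma}

\begin{proof}
We use two theorems of Mertens; see \cite[Appendix~I]{DM}. A nonnegative optional process with finite optimal stopping value has a Snell envelope, which is an optional strong supermartingale. Any nonnegative optional strong supermartingale is uniquely of the form $M-K$, with $M$ a c\`adl\`ag local martingale and $K$ predictable and nondecreasing, $K_0=0$.

Write $\{A<\infty\}=\bigcup_n\lb0,T_n\rb$ with $A_{T_n}\leq n$ and set $Y=(G-\psi(X))^+-A$. Let $Z^n$ be the Snell envelope of $Y^{T_n}\geq-n$; then $E[Z^n_0]\leq V(G,\psi,A)$. On $\lb0,T_k\rb$, the sequence $(Z^n)_{n\geq k}$ increases to a limit $Z\geq Y$, and $Z^{T_k}$ is an optional strong supermartingale by monotone convergence. By uniqueness, the decompositions of the processes $Z^{T_k}$ are consistent, so that $Z=M-K$ on $\{A<\infty\}$. Since $M\geq Y$ and $M_0=Z_0$, the first claim follows.

If $G\leq N$ for a uniformly integrable martingale $N$, then $Z\leq N$. Let $\tau\in\cT$. We have $0\leq K_\tau\leq M_\tau+A_\tau$, which is integrable by~\eqref{eq:weak}. As $-A_\tau\leq M\leq N+K_\tau$ on $\lb0,\tau\rb$, the process $M^\tau$ is of class~(D), and localization yields $E[M_\tau]=E[M_0]$.
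\end{proof}

Next, we recall a lemma of Koml\'os type \cite[Lemma~A1.1]{DS}: if $f_n$ are $[0,\infty]$-valued random variables, there are $\tilde f_n\in\conv\{f_n,f_{n+1},\dots\}$ which converge a.s.\ in $[0,\infty]$.\footnote{Infinite values cause no difficulty. If $\tilde f_n$ minimizes $E[e^{-f}]$ over $\conv\{f_n,f_{n+1},\dots\}$ up to $1/n$, the identity $(e^{-a/2}-e^{-b/2})^2=e^{-a}+e^{-b}-2e^{-(a+b)/2}$ shows that $e^{-\tilde f_n/2}$ is Cauchy in $L^2$.} Working on the product with $\mathbb N$, we can treat countably many sequences with the same weights. Such \emph{forward convex combinations} preserve convergence wherever it already holds. The two-step extraction in the next proof is taken from Campi and Schachermayer~\cite{CS}.

\begin{lemma}\label{le:helly}
Let $A^n$ be predictable additive functionals. There are forward convex combinations $\tilde A^n$ and a predictable additive functional $A$ such that, almost surely, $\tilde A^n_t\to A_t$ for all $t\geq0$.
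\end{lemma}

\begin{proof}
After passing to forward convex combinations, the Borel set $W_1\subseteq W$ where $A^n_r$ converges for all rational $r$ has full measure under the law of~$X$. On $W_1$, monotonicity implies convergence at all continuity points of $t\mapsto\liminf_nA^n_t\in[0,\infty]$. Hence, the Borel set of all $(t,w)\in\R_+\times W_1$ where convergence fails has countable $w$-sections. By the Lusin--Novikov theorem \cite[Theorem~18.10]{Kechris}, it is covered by the graphs of countably many Borel times, and its projection to $W$ is Borel. A second passage to forward convex combinations yields a.s.\ convergence at each of these times. For the resulting sequence $\tilde A^n$, the set $W_0$ of paths where convergence holds for all~$t$ has full measure, and it is Borel by the argument just given.

Set $A=\lim\tilde A^n$ on $W_0$ and $A_t=\infty\1_{t>0}$ outside $W_0$; then $A$ is Borel and predictable. Additivity is trivial if $t=0$ or $A_t(w)=\infty$. In the remaining case, $w\in W_0$ and $\tilde A^n_t(w)$ has a finite limit. Then, for all $s$ and large $n$,
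$$
  \tilde A^n_s(\theta_tw)=\tilde A^n_{t+s}(w)-\tilde A^n_t(w)\to A_{t+s}(w)-A_t(w).
$$
Thus $\theta_tw\in W_0$ and $A_{t+s}(w)=A_t(w)+A_s(\theta_tw)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:closed}]
Passing to a subsequence, we may assume that the costs converge. Since $\cD(G^n)$ is convex and decreasing in $n$, we may also replace the triplets by forward convex combinations. Hence, we can assume that $\psi_n\to\psi:=\limsup\psi_n$ holds $\nu$-a.s.\ and that $A^n\to A$ as in Lemma~\ref{le:helly}. Fatou's lemma gives $\nu(\psi)\leq\liminf\nu(\psi_n)$ and $\xi[A]\leq\liminf\xi[A^n]$. In view of Lemma~\ref{le:snell}, it remains to show that
\begin{equation}\label{eq:lscV}
  V(G,\psi,A)\leq\liminf_{n\to\infty}E[M^n_0].
\end{equation}

Let $\sigma$ be a bounded stopping time with $A_\sigma\leq c$. The predictable processes $H^m=\sup_{n\geq m}A^n$ satisfy $P\{H^m_\sigma\leq c+1\}\to1$. By Lemma~\ref{le:localization}, there are stopping times $\sigma_m\leq\sigma$ with $H^m_{\sigma_m}\leq c+1$ and $P\{\sigma_m=\sigma\}\to1$. For $n\geq m$, the definition of $\cD(G^n)$ and~\eqref{eq:superm} yield
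$$
  E\big[(G^n_{\sigma_m}-\psi_n(X_{\sigma_m}))^+\big]-E[A^n_{\sigma_m}]\leq E[M^n_0].
$$
Our choice of $\psi$ ensures that $\liminf_n(G^n-\psi_n(X))^+\geq(G-\psi(X))^+$, even where $X$ lies in a $\nu$-nullset. Using Fatou's lemma for the first term and bounded convergence for the second, we obtain
$$
  E\big[(G_\sigma-\psi(X_\sigma))^+\1_{\sigma_m=\sigma}\big]-E[A_\sigma]\leq\liminf_{n\to\infty}E[M^n_0].
$$
Letting $m\to\infty$ proves~\eqref{eq:lscV}.
\end{proof}

\section{Duality for Semicontinuous Rewards}\label{se:usc}

To exploit the topology of $\Omega\times\R_+$, it is convenient to admit rewards that are not adapted. If $H\geq0$ is Borel, its optional projection $\op H$ satisfies $E[H_\tau]=E[\op H_\tau]$ for all finite randomized stopping times, so that $\bS(H)=\bS(\op H)$. Let $\cU$ be the set of bounded upper semicontinuous functions $\Omega\times\R_+\to\R_+$.

\begin{lemma}\label{le:usc}
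We have $\bI(\op H)=\bS(H)$ for all $H\in\cU$.
\end{lemma}

\begin{proof}
Let $b>\bS(H)$; by~\eqref{eq:weak} it suffices to show that $\bI(\op H)\leq b$. We extend $H$ to $t=\infty$ by its supremum. Consider the convex cone of all pairs $(\psi,g)$ where $g\geq0$ is a bounded Borel function with $\xi(g)<\infty$ and $\psi$ is a finite sum of functions $U^\lambda h$ with $\lambda>0$ and $h\geq0$ bounded and Borel. For $\pi=(\sigma,\Theta)\in\cR$, set
$$
  L(\pi;\psi,g)=E[H_\sigma\1_\Theta]+\nu(\psi)-\beta_{\sigma,\Theta}(\psi)+\xi(g)-\xi_\sigma(g)\in[-\infty,\infty).
$$
This is upper semicontinuous in $\pi$ by Lemma~\ref{le:compact}.

For each $\pi$, there is a pair with $L(\pi;\psi,g)<b$. Indeed, if $\xi_\sigma\leq\xi$ fails, we take for $g$ a large multiple of an indicator function. If $\beta_{\sigma,\Theta}\leq\nu$ fails, a suitable $\psi$ exists by~\eqref{eq:resolventOrder}. If both inequalities hold, Lemma~\ref{le:completion} and $H\geq0$ show that $L(\pi;0,0)\leq\bS(H)$.

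By compactness, there are pairs $(\psi_i,g_i)$, $1\leq i\leq m$, with $\min_iL(\pi;\psi_i,g_i)<b$ for all $\pi$. As $\pi$ ranges over the marked stopping times with bounded $\sigma$, the vectors $(L(\pi;\psi_i,g_i))_{i\leq m}$ form a convex subset of $\R^m$ disjoint from $[b,\infty)^m$. Separating these two sets, we find a convex combination $(\psi,g)$ of the pairs such that $L(\pi;\psi,g)\leq b$ whenever $\sigma$ is bounded. We apply this to bounded non-randomized $\sigma$ and $\Theta=\{\op H_\sigma>\psi(X_\sigma)\}$. With $A_t=\int_0^tg(X_s)\,ds$, the result is
$$
  V(\op H,\psi,A)+\nu(\psi)+\xi[A]\leq b,
$$
and Lemma~\ref{le:snell} completes the proof.
\end{proof}

Let $\bC$ be a $[0,\infty]$-valued functional on the set of all functions $\Omega\times\R_+\to[0,\infty]$. It is a \emph{$\cU$-capacity} if it is monotone, continuous along all increasing sequences, and continuous along decreasing sequences in $\cU$. In that case, the functional form of Choquet's theorem (see~\cite{Kellerer}) states that
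\begin{equation}\label{eq:choquet}
  \bC(F)=\sup\{\bC(H):\,H\in\cU,\ H\leq F\}\quad\mbox{for all Borel }F\geq0.
\end{equation}

\begin{lemma}\label{le:capacity}
The functional $\bC(F):=\inf\{\bI(\op H):\,H\geq F,\ H\mbox{ Borel}\}$ is a $\cU$-capacity, and $\bC(H)=\bI(\op H)$ for Borel $H$.
\end{lemma}

\begin{proof}
Monotonicity and the last claim are clear. On $\cU$ we have $\bC=\bS$, which is continuous along decreasing sequences because $\cT$ is compact. Let $F_n\uparrow F$ and $\sup_n\bC(F_n)<\infty$. Taking the pointwise infimum of a minimizing sequence, we find Borel functions $H^n\geq F_n$ with $\bI(\op H^n)=\bC(F_n)$. After replacing $H^n$ by $\inf_{k\geq n}H^k$, they increase to some $H\geq F$. Then $\op H^n\uparrow\op H$, and Proposition~\ref{pr:closed} yields $\bC(F)\leq\bI(\op H)\leq\lim_n\bC(F_n)$.
\end{proof}

\section{Main Results}\label{se:main}

\subsection{Duality}

\begin{theorem}\label{th:duality}
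Let $X$ be a c\`adl\`ag strong Markov process as in Section~\ref{se:prelim}, with initial law $\mu$, and suppose that $\nu$ admits an embedding with $\sigma$-finite occupation measure. For every optional process $G$ with values in $[0,\infty]$,
$$
  \bS(G)=\bI(G)\in[0,\infty].
$$
If this value is finite, there exists a dual optimizer $(M,\psi,A)\in\cD(G)$.
\end{theorem}

\begin{proof}
Since $\cF$ is the completion of the Borel $\sigma$-field, $G$ is indistinguishable from a Borel function on $\Omega\times\R_+$. By~\eqref{eq:choquet} and Lemmas~\ref{le:usc} and~\ref{le:capacity},
$$
  \bI(G)=\bC(G)=\sup\{\bS(H):\,H\in\cU,\ H\leq G\}\leq\bS(G).
$$
The converse inequality is~\eqref{eq:weak}. For the attainment, we apply Proposition~\ref{pr:closed} to $G^n=G$ and a minimizing sequence.
\end{proof}

\begin{remark}
The theorem contains Kellerer's for two marginals. Indeed, up to Borel isomorphism, we may place $\mu$ on $[0,1]$ and $\nu$ on $[2,3]$. Let $X_t=X_0+t$ in its natural filtration and $G_t=f(X_0,X_t)\1_{[2,3]}(X_t)$. Then $\cT$ corresponds to the set of all couplings and $M\equiv m(X_0)$ is constant in time. Splitting $A$ at the passage through~$2$, we have $A_t=a(X_0)+b(X_t)$ when $X_t\geq2$. Thus, $(m+a,\psi+b)$ is a pair of integrable Kantorovich potentials for $f$.
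\end{remark}

\subsection{The Structure of Polar Sets}

An optional set $F\subseteq\Omega\times\R_+$ is \emph{$\cT$-polar} if $\bS(\1_F)=0$. In analogy to \cite[Theorem~3.2]{BNT}, there are exactly two reasons for this: the position is negligible for $\nu$, or the path has crossed a barrier. The barriers are Markovian, in that they are described by a single additive functional.

\begin{theorem}\label{th:polar}
There exists a moderator $A^*$ with values in $\{0,\infty\}$ such that $\Lambda:=\{A^*=0\}$ has the following properties.
\begin{enumerate}
\item Every moderator is finite on $\Lambda$, and it vanishes on $\Lambda$ if its integral is zero.
\item An optional set $F$ is $\cT$-polar if and only if $F\subseteq\{X\in N\}\cup\Lambda^c$ for some Borel set $N$ with $\nu(N)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The moderators with $\xi[A]=0$ are stable under countable sums. Writing $S_A=\inf\{t:A_t>0\}$, we can therefore maximize $E[e^{-S_A}]$ over this class, and then maximize $P\{S_A<\infty,\,A_{S_A}>0\}$ among the maximizers. Let $A^*$ be $\infty$ times the resulting functional. If $\xi[A]=0$, comparing $A^*$ with $A^*+A$ shows that $A=0$ on $\Lambda$. For a general moderator, we apply this to the additive functional $\infty\1_{A=\infty}$. This proves~(i).

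The condition in (ii) is sufficient because $\xi[A^*]=0$. Conversely, if $F$ is polar, Theorem~\ref{th:duality} yields $(M,\psi,A)\in\cD(\1_F)$ with $E[M_0]=\nu(\psi)=\xi[A]=0$. On $\Lambda$ we have $A=0$ and $M\geq0$, and then $M=0$ by~\eqref{eq:superm}, Lemma~\ref{le:localization} and the section theorem. Thus, we can take $N=\{\psi\geq1\}$.
\end{proof}

\begin{corollary}\label{co:entrance}
Suppose that all elements of $\cT$ coincide with one non-randomized stopping time $\tau$. Then $\tau=\inf\{t\geq0:X_t\in R\}$ for a Borel set $R\subseteq\cX$.
\end{corollary}

\begin{proof}
The set $\lb0,\tau\lb$ is polar and contained in $\Lambda$, hence contained in $\{X\in N\}$ with $\nu(N)=0$. Take $R=N^c$.
\end{proof}

\subsection{Monotonicity Principle}

\begin{corollary}\label{co:monotonicity}
Let $G\geq0$ be optional with $\bS(G)<\infty$, let $(M,\psi,A)$ be a dual optimizer and set
$$
  \Gamma=\{A<\infty\}\cap\{M+A+\psi(X)=G\}.
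$$
\begin{enumerate}
\item An embedding $\tau\in\cT$ is optimal if and only if it is concentrated on $\Gamma$ and $M^\tau$ is a uniformly integrable martingale.
\item If $G$ is dominated by a uniformly integrable martingale, $M$ can be chosen such that $\tau\in\cT$ is optimal if and only if it is concentrated on~$\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Optimality means that both inequalities in~\eqref{eq:weak} are equalities. The second one reads $E[M_\tau]=E[M_0]$, which by~\eqref{eq:superm} is equivalent to $M_\sigma=E[M_\tau|\cF_\sigma]$ for all $\sigma\leq\tau$. For~(ii), note that $V(G,\psi,A)\leq E[M_0]$ by~\eqref{eq:superm}, and replace $M$ by the process from Lemma~\ref{le:snell}.
\end{proof}

For Brownian motion on the line, a principle as in (ii) was found in~\cite{BNS}. It is shown there that without an integrability condition, optimality cannot be characterized by any set.

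\section{Brownian Transport in Higher Dimensions}\label{se:brownian}

In this section, $X=B$ is a Brownian motion in $\R^d$, $d\geq2$, on the space of continuous paths with its augmented filtration. We assume that $\mu,\nu$ have finite first moments and that a uniformly integrable embedding exists. By Remark~\ref{rk:minimal}, $\cT$ is the set of all such embeddings. We refer to~\cite{BG} for the potential theory of Brownian motion.

\subsection{Superharmonic Moderators}

For an open set $O$, let $T_O=\inf\{t\geq0:B_t\notin O\}$.

\begin{proposition}\label{pr:superharmonic}
Let $\mu,\nu$ have bounded densities. Then $\xi$ has a continuous density $u$, and $D=\{u>0\}$ has the following properties.
\begin{enumerate}
\item For every moderator $A$, there is a superharmonic function $\chi$ on $D$ such that $A+\chi(B)$ is a local martingale on $\lb0,T_D\lb$.
\item An optional set is $\cT$-polar if and only if it is contained in $\{B\in N\}\cup\{t\geq T_D,\,t>0\}$ for a $\nu$-nullset $N$.
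\end{enumerate}
\end{proposition}

With $M'=M+A+\chi(B)$ and $\psi'=\psi-\chi$, a dual optimizer thus takes the form $M'+\psi'(B)\geq G$ on $\lb0,T_D\lb$. The function $\psi'$ is integrable modulo a superharmonic function, just as it is integrable modulo a concave function in~\cite{BNT}.

\begin{proof}
We identify $\mu,\nu$ with their densities. By Remark~\ref{rk:minimal}, $\xi$ is locally finite, and It\^o's formula gives $\frac12\Delta\xi=\nu-\mu$. Hence $\xi$ has a density $u\in W^{2,p}_{\mathrm{loc}}$ for all $p<\infty$. In particular, $u$ is continuous, and $\mu=\nu$ a.e.\ on $D^c$.

(i) For open $O\Subset D$, set $\chi_O(y)=E_y[A_{T_O}]$. With Lebesgue measure on $O$ as initial measure, $T_O$ has the occupation density $y\mapsto E_y[T_O]$, which is bounded by a multiple of $u$. Thus, Corollary~\ref{co:comparison} gives
\begin{equation}\label{eq:chiIntegrable}
  \int_O\chi_O(y)\,dy\leq c_O\,\xi[A]
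\end{equation}
for a constant $c_O$. By additivity, $\chi_O(y)=E_y[A_\rho+\chi_O(B_\rho)]$ for all stopping times $\rho\leq T_O$, so that $\chi_O$ is strongly supermedian for the process killed at~$T_O$. Such a function agrees with its excessive regularization $\hat\chi_O$ outside a semipolar set~\cite{Mertens}. Semipolar sets are polar for Brownian motion, and as $\mu$ has a density, they are not visited at any time. By~\eqref{eq:chiIntegrable}, $\hat\chi_O$ is superharmonic on $O$.

If $O\subseteq O'\Subset D$, then $\chi_{O'}=\chi_O+E_\cdot[\chi_{O'}(B_{T_O})]$, and the last term is harmonic on $O$. Hence, the Riesz measures of the functions $\hat\chi_O$ are the restrictions of one Radon measure on $D$. As $\Delta$ is surjective on the distributions on $D$ \cite[Theorem~4.4.6]{Hormander}, this is the Riesz measure of a superharmonic function~$\chi$, and $\chi-\hat\chi_O$ is harmonic on $O$. The process $A+\chi_O(B)$ stopped at $T_O$ is the optional projection of the integrable variable $A_{T_O}$, hence a martingale. The claim follows by letting $O\uparrow D$.

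(ii) By~\eqref{eq:chiIntegrable} for $A^*$, we have $\lb0,T_D\lb\ \subseteq\Lambda$. Thus, Theorem~\ref{th:polar} shows that the condition is necessary. Conversely, let $\tau\in\cT$, let $K\subseteq D^c$ be compact and let $\zeta=\inf\{t>0:B_t\in K\}$. The function $a=E_\cdot[e^{-\zeta}]$ is the $1$-potential of a finite measure $\kappa$ on $K$. By~\eqref{eq:balance}, $u=U^1\mu-U^1\nu+U^1u$ almost everywhere, and then everywhere by fine continuity. Integrating against $\kappa$ yields
$$
  \mu(a)-\nu(a)+\xi(a)=\kappa(u)=0.
$$
That is, $E[C^\Phi_\tau]=0$ for $\Phi=e^{-\zeta}$ and $\lambda=1$. The computation in~\eqref{eq:afterZeta} applies to this $\zeta$ and shows that $\tau\leq\zeta$. Almost every point of $K$ is a density point and hence regular for $K$. Exhausting $D^c$ by compacts, we conclude that $\tau\leq T_D$. In particular, the mass $\mu|_{D^c}=\nu|_{D^c}$ is stopped at time zero, so that no other path can stop in $D^c$. Thus $\tau<T_D$ on $\{\tau>0\}$.
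\end{proof}

\subsection{Monge's Problem}

\begin{theorem}\label{th:monge}
Let $\mu$ be absolutely continuous. Each of the problems
$$
  \max_{\tau\in\cT}E|B_\tau-B_0|\qquad\mbox{and}\qquad\min_{\tau\in\cT}E|B_\tau-B_0|
$$
has a solution, and the joint law of $(B,\tau)$ is unique. The maximizer is of the form
$$
  \tau=\inf\{t\geq0:\,(B_0,B_t)\in R\}
$$
for a Borel set $R\subseteq\R^d\times\R^d$. The minimizer stops the mass $\mu\wedge\nu$ at time zero and is of this form otherwise.
\end{theorem}

The use of the gradient of the distance in Step~2 below is the stochastic twist argument of~\cite{GKPmonge}, where its application to this cost is attributed to Lim. Theorem~\ref{th:duality} supplies the dual optimizer that it requires. We differentiate at positive times, where $(B_0,B_t)$ has a density, so that no regularity of that optimizer is needed.

\begin{proof}
Existence follows from the compactness of $\cT$, since $|B_t-B_0|$ is continuous and uniformly integrable over $\cT$. Let $f(x,y)=\pm|x-y|$. We apply Theorem~\ref{th:duality} to $G_t=f(B_0,B_t)+|B_0|+|B_t|\geq0$ and then subtract $|B_0|$ from $M$ and $|\cdot|$ from $\psi$. With $Z=M+A$, we have
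$$
  f(B_0,B)-\psi(B)\leq Z\quad\mbox{on}\quad\{A<\infty\},
$$
and we let $\Gamma$ be the subset where equality holds. These objects are fixed from now on. Let $\tau$ be any optimizer. By Corollary~\ref{co:monotonicity}, $\tau$ is concentrated on~$\Gamma$ and $M^\tau$ is a uniformly integrable martingale. We shall use the following fact about randomized stopping times $\sigma\leq\tau$:
\begin{equation}\label{eq:noLine}
\begin{gathered}
  \mbox{a.s.\ on $\{\sigma<\tau\}$, the conditional law of $B_\tau$ given $\cF_\sigma$}\\
  \mbox{is not concentrated on a line through $B_\sigma$.}
\end{gathered}
\end{equation}
Indeed, on the event where this fails, choose an $\cF_\sigma$-measurable unit normal~$v$ to such a line. By uniform integrability, the real Brownian motion $v\cdot(B-B_\sigma)$ vanishes on $[\sigma,\tau]$, so that the event is null.

\emph{Step 1: A value function.} For a stopping time $\rho$ of the uncompleted right-continuous filtration, set
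$$
  v_\rho(x,y)=E_y[f(x,B_\rho)-\psi(B_\rho)-A_\rho]
$$
if $\rho$ is finite and $B_\rho,\psi(B_\rho),A_\rho$ are integrable under $P_y$, and $v_\rho(x,y)=-\infty$ otherwise. Choose a countable family $(\rho_k)$ such that for all $x\in\mathbb Q^d$, the function $J(x,\cdot):=\sup_kv_{\rho_k}(x,\cdot)$ is the essential supremum of all $v_\rho(x,\cdot)$ with respect to Lebesgue measure. We use the same formula to define $J$ for all $x\in\R^d$. Then $J$ is Borel, and $J(\cdot,y)$ is either $1$-Lipschitz or identically infinite. For any $\rho$, we have $v_\rho(\cdot,y)\leq J(\cdot,y)$ for a.e.\ $y$.

Let $\sigma\leq\tau$. We apply~\eqref{eq:superm} with $\sigma'=\sigma+\rho_k\circ\theta_\sigma$ where $v_{\rho_k}(\cdot,B_\sigma)$ is finite and $\sigma'=\sigma$ elsewhere, and obtain
\begin{equation}\label{eq:Jupper}
  J(B_0,B_\sigma)\leq Z_\sigma.
\end{equation}
Suppose in addition that $\sigma$ is concentrated on $\Gamma$, and fix $t\geq0$. We claim that, a.s.\ on $\{\sigma>t\}$,
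\begin{equation}\label{eq:Jlower}
  J(x,B_t)\geq Z_t+E[f(x,B_\sigma)-f(B_0,B_\sigma)|\cF_t]\quad\mbox{for all }x\in\R^d.
\end{equation}
Since $f(B_0,B_\sigma)-\psi(B_\sigma)-A_\sigma=M_\sigma$ and $M^\tau$ is a uniformly integrable martingale, the right-hand side equals $E[f(x,B_\sigma)-\psi(B_\sigma)-(A_\sigma-A_t)|\cF_t]$, all terms being integrable. The path up to time $t$ and the randomization can be represented in law as a Borel function of $B_t$ and an independent uniform variable. For each fixed value of that variable, $(\sigma-t)^+$ is a stopping time $\rho$ of the shifted path, and the conditional expectation is $v_\rho(x,B_t)$. As $B_t$ has a density, \eqref{eq:Jlower} follows by Fubini's theorem.

\emph{Step 2: Positive times.} Let $t>0$ and let $\sigma$ be as in~\eqref{eq:Jlower}. On $\{\sigma>t\}$, the inequalities~\eqref{eq:Jupper} at time $t\wedge\tau$ and~\eqref{eq:Jlower} show that $J(\cdot,B_t)$ is finite and that~\eqref{eq:Jlower} is an equality for $x=B_0$. Since $(B_0,B_t)$ has a density, the theorems of Rademacher and Fubini imply that $J(\cdot,B_t)$ is a.s.\ differentiable at $B_0$. Brownian motion does not return to its starting point, so that $n_s=(B_s-B_0)/|B_s-B_0|$ is defined for $s>0$ and the right-hand side of~\eqref{eq:Jlower} is differentiable at $B_0$ as well. Therefore,
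\begin{equation}\label{eq:twist}
  \nabla_xJ(B_0,B_t)=\mp E[n_\sigma|\cF_t]\quad\mbox{on}\quad\{\sigma>t\}.
\end{equation}

Suppose that $\Gamma\,\cap\,\rb t,\tau\lb$ is not evanescent. The section theorem provides a randomized stopping time $\sigma_0$ with graph in that set and $P\{\sigma_0<\infty\}>0$. Let $\Theta\in\cF_{\sigma_0}$ be a subset of $\{\sigma_0<\infty\}$. Comparing~\eqref{eq:twist} for $\tau$ and for $\sigma=\sigma_0\1_\Theta+\tau\1_{\Theta^c}$, we see that $E[(n_\tau-n_{\sigma_0})\1_\Theta]=0$. That is, $E[n_\tau|\cF_{\sigma_0}]=n_{\sigma_0}$ on $\{\sigma_0<\infty\}$. As these are unit vectors, $n_\tau=n_{\sigma_0}$ on that event, contradicting~\eqref{eq:noLine}. Since $t>0$ was arbitrary,
\begin{equation}\label{eq:hitGamma}
  \tau=\inf\{s>0:\,(\omega,s)\in\Gamma\}\quad\mbox{on}\quad\{\tau>0\}.
\end{equation}

\emph{Step 3: Time zero.} Let $f(x,y)=|x-y|$ and $N=\{y:J(y,y)\leq-\psi(y)\}$. On $\{\tau=0\}$ we have $Z_0=-\psi(B_0)$, so that $B_0\in N$ by~\eqref{eq:Jupper}. On $\{\tau>t\}$ with $t>0$, we use~\eqref{eq:Jlower} with $x=B_t$. The triangle inequality, which is strict in the mean by~\eqref{eq:noLine}, gives
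$$
  J(B_t,B_t)>Z_t-|B_t-B_0|\geq-\psi(B_t).
$$
Hence $P\{B_0\in N,\tau>t\}\leq P\{B_0\in N,B_t\notin N\}$, and this tends to zero as $t\to0$ because $\mu$ has a density. Thus $\{\tau=0\}=\{B_0\in N\}$. Together with~\eqref{eq:hitGamma}, it follows that the maximizer is unique and non-randomized.

Next, let $f(x,y)=-|x-y|$ and consider the universally measurable set
$$
  N=\{y:\,J(x,y)>f(x,y)-\psi(y)\mbox{ for all }x\neq y\}.
$$
On $\{\tau>0\}$, using~\eqref{eq:Jlower} with $t=0$ and~\eqref{eq:noLine} as before, we have
$$
  J(x,B_0)>Z_0-|x-B_0|\geq f(x,B_0)-\psi(B_0)\quad\mbox{for all }x\neq B_0;
$$
that is, $B_0\in N$. On the other hand, \eqref{eq:Jupper} for $\sigma=\tau$ shows that $B_\tau\notin N$ on this event. If $\alpha$ is the law of $B_0$ on $\{\tau=0\}$, it follows that $\mu-\alpha$ and $\nu-\alpha$ are mutually singular; i.e., $\alpha=\mu\wedge\nu$. Together with~\eqref{eq:hitGamma}, this determines the law of $(B,\tau)$. The restriction of $\tau$ to $\{\tau>0\}$ is a minimizer for $(\mu-\alpha,\nu-\alpha)$. For the last claim, we may therefore assume that $\mu\wedge\nu=0$, and then the minimizer is non-randomized as well.

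\emph{Step 4: The barrier.} Consider the Markov process $(B_0,B_t)$, with the law of $(B_0,B_\tau)$ as its target. The embedding $\tau$ has a $\sigma$-finite occupation measure, with second marginal $\xi$. Hence, any minimal embedding for this process belongs to $\cT(\mu,\nu)$. It has the same reward as $\tau$ and thus equals $\tau$. It remains to apply Corollary~\ref{co:entrance}.
\end{proof}

\section{Counterexamples}\label{se:counter}

We close with two examples concerning the variable $A$. The first one shows that for a general process, it cannot be absorbed into $M$ and $\psi$ as in Proposition~\ref{pr:superharmonic}.

\begin{example}[Duality Gap Without Additive Functionals]\label{ex:needA}
We construct a problem where
\begin{enumerate}
\item the reward is $G_t=t$ and $\bS(G)=1$;
\item there are no local martingale $M$ and Borel function $\psi$ such that $M+\psi(X)\geq G$ outside a $\cT$-polar set and $E[M_\tau+\psi(X_\tau)]<\infty$ for all $\tau\in\cT$.
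\end{enumerate}

Let $\cX=[0,1]$, let $\nu$ be the Lebesgue measure and $\mu(dx)=2x\,dx$. At the points $e_1<e_2<\dots$ of a Poisson process of rate one, $X$ jumps to an independent position with law $\nu$; we use the natural filtration. Then $e_1$ embeds $\nu$ and has occupation measure $\mu$. If $\eta$ is the occupation measure of any integrable embedding, Dynkin's formula gives $\eta=\mu+(\eta(\cX)-1)\nu$, and $\eta\geq0$ forces $\eta(\cX)\geq1$. Thus $\xi=\mu$ and $\bS(G)=1$, and a dual optimizer is given by $M=0$, $\psi=0$, $A_t=t$.

Suppose that $(M,\psi)$ is as in (ii). We have $A^*_{e_1}=0$ under $P_x$ for a.e.\ $x$, and hence $A^*=0$ by additivity. Moreover, $X$ a.s.\ avoids any given $\nu$-nullset. By Theorem~\ref{th:polar}, the inequality in (ii) thus holds up to evanescence. Choose a stopping time $S$ which reduces $M$ and satisfies $P\{e_1\leq S\}>0$. On this event, $M_{e_1}$ and hence $\psi(X_{e_1})$ are integrable. As the event belongs to $\cF_{e_1-}$, it is independent of $X_{e_1}$. It follows that $\psi\in L^1(\nu)$, and then $M_{e_1}\in L^1(P)$. On $\lb e_1,e_n\rb$, the process $M$ has the integrable lower bound $-\sum_{k\leq n}|\psi(X_{e_k})|$. Therefore,
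$$
  n=E[e_n]\leq E[M_{e_n}]+\nu(\psi)\leq E[M_{e_1}]+\nu(\psi)
$$
for all $n$, a contradiction.
\end{example}

The second example, modeled on \cite[Example~8.1]{BNT}, explains why we depart from the customary right-continuity of additive functionals.

\begin{example}[Duality Gap With Right-Continuous Functionals]
Let $X$ be a Brownian motion, let $\mu=\nu$ be standard Gaussian and $G_t=\1_{t>0}$. Then $\cT=\{0\}$ and $\bS(G)=0$, and a dual optimizer is given by $M=0$, $\psi=0$, $A_t=\infty\1_{t>0}$. Now let $(M,\psi,A)\in\cD(G)$ and suppose that $A$ is right-continuous at zero. Since $\psi$ is finite a.e.\ and $\mu$ has a density, $\psi(X_t)\to\psi(X_0)$ in probability as $t\downarrow0$. Passing to the limit in the dual inequality yields $M_0+\psi(X_0)\geq1$, so that the cost of the triplet is at least one.
\end{example}

\begin{thebibliography}{99}
\small

\bibitem{BC}
J.~R. Baxter and R.~V. Chacon. Compactness of stopping times. \emph{Z. Wahrsch. Verw. Gebiete}, 40:169--181, 1977.

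\bibitem{BM}
E.~Bayraktar and C.~W. Miller. Distribution-constrained optimal stopping. \emph{Math. Finance}, 29:368--406, 2019.

\bibitem{BCH}
M.~Beiglb\"ock, A.~M.~G. Cox, and M.~Huesmann. Optimal transport and Skorokhod embedding. \emph{Invent. Math.}, 208:327--400, 2017.

\bibitem{BEES}
M.~Beiglb\"ock, M.~Eder, C.~Elgert, and U.~Schmock. Geometry of distribution-constrained optimal stopping problems. \emph{Probab. Theory Related Fields}, 172:71--101, 2018.

\bibitem{BNS}
M.~Beiglb\"ock, M.~Nutz, and F.~Stebegg. Fine properties of the optimal Skorokhod embedding problem. \emph{J. Eur. Math. Soc.}, 24:1389--1429, 2022.

\bibitem{BNT}
M.~Beiglb\"ock, M.~Nutz, and N.~Touzi. Complete duality for martingale optimal transport on the line. \emph{Ann. Probab.}, 45:3038--3074, 2017.

\bibitem{BG}
R.~M. Blumenthal and R.~K. Getoor. \emph{Markov Processes and Potential Theory}. Academic Press, 1968.

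\bibitem{CS}
L.~Campi and W.~Schachermayer. A super-replication theorem in Kabanov's model of transaction costs. \emph{Finance Stoch.}, 10:579--596, 2006.

\bibitem{DeMarch}
H.~De~March. Quasi-sure duality for multi-dimensional martingale optimal transport. arXiv:1805.01757, 2018.

\bibitem{DS}
F.~Delbaen and W.~Schachermayer. A general version of the fundamental theorem of asset pricing. \emph{Math. Ann.}, 300:463--520, 1994.

\bibitem{DM}
C.~Dellacherie and P.-A. Meyer. \emph{Probabilities and Potential}, Volumes A and~B. North-Holland, 1978 and 1982.

\bibitem{GKL}
N.~Ghoussoub, Y.-H. Kim, and T.~Lim. Optimal Brownian stopping when the source and target are radially symmetric distributions. \emph{SIAM J. Control Optim.}, 58:2765--2789, 2020.

\bibitem{GKPpde}
N.~Ghoussoub, Y.-H. Kim, and A.~Z. Palmer. PDE methods for optimal Skorokhod embeddings. \emph{Calc. Var. Partial Differential Equations}, 58:113, 2019.

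\bibitem{GKPmonge}
N.~Ghoussoub, Y.-H. Kim, and A.~Z. Palmer. A solution to the Monge transport problem for Brownian martingales. \emph{Ann. Probab.}, 49:877--907, 2021.

\bibitem{GKPsub}
N.~Ghoussoub, Y.-H. Kim, and A.~Z. Palmer. Optimal stopping of stochastic transport minimizing submartingale costs. \emph{Trans. Amer. Math. Soc.}, 374:6963--6989, 2021.

\bibitem{GTT}
G.~Guo, X.~Tan, and N.~Touzi. Optimal Skorokhod embedding under finitely many marginal constraints. \emph{SIAM J. Control Optim.}, 54:2174--2201, 2016.

\bibitem{HK}
D.~Hobson and M.~Klimmek. Robust price bounds for the forward starting straddle. \emph{Finance Stoch.}, 19:189--214, 2015.

\bibitem{HN}
D.~Hobson and A.~Neuberger. Robust bounds for forward start options. \emph{Math. Finance}, 22:31--56, 2012.

\bibitem{Hormander}
L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 2nd edition, 1990.

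\bibitem{JM}
J.~Jacod and J.~M\'emin. Sur un type de convergence interm\'ediaire entre la convergence en loi et la convergence en probabilit\'e. In \emph{S\'eminaire de Probabilit\'es XV}, Lecture Notes in Math. 850, pages 529--546. Springer, 1981.

\bibitem{Kechris}
A.~S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{Kellerer}
H.~G. Kellerer. Duality theorems for marginal problems. \emph{Z. Wahrsch. Verw. Gebiete}, 67:399--432, 1984.

\bibitem{Mertens}
J.-F. Mertens. Strongly supermedian functions and optimal stopping. \emph{Z. Wahrsch. Verw. Gebiete}, 26:119--139, 1973.

\bibitem{NST}
M.~Nutz, F.~Stebegg, and X.~Tan. Multiperiod martingale transport. \emph{Stochastic Process. Appl.}, 130:1568--1615, 2020.

\bibitem{Rost}
H.~Rost. The stopping distributions of a Markov process. \emph{Invent. Math.}, 14:1--16, 1971.

\end{thebibliography}

\end{document}
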